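\documentclass[oneside,english,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title{Changing the winding number by changing signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any two integers, we construct two maps of the circle to itself, H\"older continuous with exponent $\frac13$, which have these winding numbers and whose Fourier coefficients are real and differ only in sign. This answers a question of Bourgain and Kozma, with the best possible regularity.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a continuous $2\pi$-periodic function with values in $\mathbb{T}=\{z:|z|=1\}$. When $f$ is smooth its winding number equals $\frac{1}{2\pi i}\int_0^{2\pi}f'\overline{f}$, and Parseval's identity turns this into
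\begin{equation}
\wind f=\sum n|\widehat{f}(n)|^{2}.\label{eq:brezis}
\end{equation}
Brezis, who found this formula, asked whether the numbers $|\widehat f(n)|$ still determine the winding number when the series diverges, that is, whether the winding number can be ``heard''. See \cite{B06} for the history.

Korevaar \cite{K99} showed that neither symmetric partial sums nor Abel means save (\ref{eq:brezis}) for all continuous $f$. Kahane \cite{K05} showed that Riemann's summation method does save it for H\"older exponents above $\frac13$, and that this method can fail at $\frac13$. Brezis \cite{B06} extended the positive result to the Sobolev space $W^{1/3,3}$.

The general question was answered by Bourgain and Kozma \cite{BK07}, who constructed continuous $f$ and $g$ with $|\widehat f|=|\widehat g|$ and winding numbers $1$ and $0$. Their construction gives only an extremely weak modulus of continuity, and it left two problems. The first is how regular such a pair can be. It was conjectured that none exists in any of the spaces $W^{1/p,p}$ (see \cite{BK07}), and the question for $W^{1/p,p}$, $p>3$, and $C^{\alpha}$, $\alpha\le\frac13$, is Open Problem 5.5 of \cite{B23}. The second problem, posed in \cite{BK07}, is whether one can have $\widehat f(n)=\pm\widehat g(n)$.

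There has been recent progress around the first problem. Cieszy\'nski \cite{C26} proved that no linear summation process recovers the winding number throughout $C^\alpha$ when $\alpha<\frac13$, and Frank and Ivanisvili \cite{FI26} proved the same for $\alpha=\frac13$. These results do not produce a pair of maps. The title of the very recent preprint \cite{P26} announces sharp regularity thresholds for determining the winding number from the moduli. We have not seen its statements or proofs, and we claim no priority for conclusions that concern moduli alone, such as the corollary below. Our aim is the stronger statement about signs, which we obtain at the critical exponent and for every pair of winding numbers.

\begin{thm*}
For any integers $d_1$ and $d_2$ there exist $f,g:\mathbb{R}/2\pi\mathbb{Z}\to\mathbb{T}$, H\"older continuous with exponent $\frac13$ and with real Fourier coefficients, such that
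\[
\widehat{f}(n)=\pm\widehat{g}(n)\quad\forall n\in\mathbb{Z},\qquad\wind f=d_1,\qquad\wind g=d_2.
\]
\end{thm*}

The regularity cannot be improved, even by a slowly varying factor. For a positive nondecreasing function $\omega$ with $\omega(0+)=0$, let $C^\omega$ be the class of maps whose modulus of continuity is $O(\omega)$. Combining the theorem with the results of Kahane and Brezis gives the following.

\begin{cor*}
One can hear the winding number in $C^\omega$ if and only if
\[
\liminf_{\delta\to0}\omega(\delta)\delta^{-1/3}=0.
\]
One can hear it in $W^{1/p,p}$, $1<p<\infty$, if and only if $p\le3$. Whenever one cannot hear it in one of these classes, knowing every coefficient up to sign does not help.
\end{cor*}

\subsection{About the proof}

Write $f=u+iv$ and $g=u-iv$, with $u$ and $v$ complex-valued. The condition $\widehat f=\pm\widehat g$ says that $u$ and $v$ have disjoint spectra. Parts with disjoint spectra also play a central role in \cite{BK07}, but we use neither the iterative corrections nor the random signs of that paper.

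Cut the circle into $36$ equal arcs and look at the values of $(u,v)$ at $36$ equally spaced points. Certain linear relations between these values force the spectra to be disjoint outside $36\mathbb{Z}$. The relations say that the values are the end points of a three-step zigzag martingale in the sense of Burkholder \cite{Bu86}. In \S\ref{sec:finite} we exhibit three curves of solutions. Each is parametrized smoothly by the mean $X$ of the values of $v$, and passing from one curve to the next produces the difference in winding numbers.

It remains to separate the spectrum of $X$ from that of the mean $Y$ of the values of $u$, which is now a piecewise smooth function of $X$. We take $X$ lacunary, so that there is only one equation per octave. To leading order these are the stationary equations of the dyadic model of turbulence (see \cite{CFP07}). Their solution is a rescaled copy of the series $\sum2^{-q/3}\sin2^qt$, which was brought into this subject by Kahane \cite{K05} and is also used in \cite{FI26}. In \S\ref{sec:lac} we solve the exact equations by a fixed point argument.

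\subsection{Notations}

For a periodic function $F$ we denote its mean by $\langle F\rangle$ and put $\widehat F(n)=\langle Fe^{-int}\rangle$. If the period is $2\pi K$ then $n$ ranges over $\frac1K\mathbb{Z}$. The spectrum of $F$ is the set where $\widehat F\ne0$. We write $\omega(\delta;F)$ for the modulus of continuity, and $C^{1/3}$ for the class where it is $O(\delta^{1/3})$. Smooth means $C^\infty$. Throughout,
\[
h(x)=\sqrt{1-x^2}.
\]
For a sequence $(u_\nu)$ indexed by $\mathbb{Z}/36\mathbb{Z}$ we put
\[
\widetilde u(l)=\frac1{36}\sum_\nu u_\nu e^{-2\pi il\nu/36},\qquad l\in\mathbb{Z}.
\]
The letters $C$ and $c$ stand for positive constants which may change from line to line.

\section{Proof}

\subsection{The finite construction}\label{sec:finite}

We need pairs $(u,v)\in\mathbb{C}^2$ with $|u+iv|=|u-iv|=1$. Only two kinds will occur. The first is $(\cos\psi,\sin\psi)$ with $\psi$ real, for which $(u+iv)/(u-iv)=e^{2i\psi}$. The second is $(0,\lambda)$ with $|\lambda|=1$, for which this ratio is $-1$.

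In $\mathbb{Z}/36\mathbb{Z}$, call the residue classes modulo $12$ \emph{triples} and the residue classes modulo $3$ \emph{blocks}. Thus there are three blocks, each made of four triples.

\begin{defn*}
A \textbf{configuration} is a family $z=(u_\nu,v_\nu)_{\nu\in\mathbb{Z}/36\mathbb{Z}}$ with $|u_\nu+iv_\nu|=|u_\nu-iv_\nu|=1$ such that
\begin{enumerate}
\item[(i)] $u$ is constant on each triple,
\item[(ii)] the mean of $v$ over a triple depends only on the block containing it,
\item[(iii)] $u$ has the same mean over all three blocks.
\end{enumerate}
Its \textbf{reflection} is the configuration $z^*=(\overline{u_{-\nu}},-\overline{v_{-\nu}})_\nu$. We put
\[
Q(z)=\prod_\nu\frac{u_\nu+iv_\nu}{u_\nu-iv_\nu}.
\]
A \textbf{branch} is a smooth map $x\mapsto Z(x)$ from an open interval into the configurations, for which $\widetilde v(0)=x$ and $\widetilde u(0)$ is real. The function $x\mapsto\widetilde u(0)$ is its \textbf{profile}.
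\end{defn*}

For example, taking all entries equal to $(h(x),x)$ gives a branch on $(-1,1)$ with profile $h$. We call it $Z_0$.

\begin{lem}\label{lem:dft}
Let $\Lambda=3\mathbb{Z}\setminus12\mathbb{Z}$. Every configuration satisfies $\widetilde u(l)=0$ for $l\notin\Lambda\cup36\mathbb{Z}$ and $\widetilde v(l)=0$ for $l\in\Lambda$.
\end{lem}

\begin{proof}
By (i) the sequence $u$ is $12$-periodic, so $\widetilde u(l)=0$ unless $3\mid l$. If $12\mid l$ then $e^{-2\pi il\nu/36}$ is constant on blocks, so by (iii) $\widetilde u(l)=0$ unless $36\mid l$. Finally, if $3\mid l$ then this exponential is constant on triples, and in computing $\widetilde v(l)$ we may replace $v$ by its means over triples. By (ii) these form a $3$-periodic sequence, so $\widetilde v(l)=0$ unless $12\mid l$.
\end{proof}

\begin{lem}\label{lem:triple}
There are smooth functions $\lambda_0,\lambda_1,\lambda_2:\mathbb{R}\to\mathbb{T}$ with
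\[
\lambda_0(\alpha)+\lambda_1(\alpha)+\lambda_2(\alpha)=1+2\cos\alpha
\]
whose values at $\alpha=0$ are $(1,1,1)$, whose values at $\alpha=\pi$ are $(1,-1,-1)$, and which satisfy $\lambda_k(2\pi/3)=ie^{2\pi ik/3}$.
\end{lem}

\begin{proof}
Put $y=1+2\cos\alpha$ and let $U$ be a small open interval around $2\pi/3$ on which $|y|<\frac12$. Outside $U$ take $(1,e^{i\alpha},e^{-i\alpha})$. On $U$ take $\lambda_0=e^{i\chi(\alpha)}$, where $\chi$ is real, smooth and compactly supported in $U$, with $\chi(2\pi/3)=\pi/2$. Write $1-y\overline{\lambda_0}=\rho e^{i\vartheta}$ with $\frac12<\rho<\frac32$ and $|\vartheta|<\pi/2$, and set
\[
\lambda_1=\lambda_0e^{i(\vartheta+\gamma)},\qquad\lambda_2=\lambda_0e^{i(\vartheta-\gamma)},\qquad\gamma=\arccos(-\rho/2).
\]
Then $\lambda_1+\lambda_2=y-\lambda_0$. Where $\chi=0$ we have $\vartheta=0$ and $\gamma=\alpha$, so the two definitions fit together. At $\alpha=2\pi/3$ we have $y=\vartheta=0$ and $\gamma=2\pi/3$.
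\end{proof}

\begin{lem}\label{lem:branches}
There are numbers $0<c_1<c_2<\frac14$ and branches $Z_1,Z_2,Z_3$, defined on open intervals $I_1\supset[0,c_1]$, $I_2\supset[c_1,c_2]$, $I_3\supset[0,c_2]$, with the following properties.
\begin{enumerate}
\item[(a)] $Z_1(c_1)=Z_2(c_1)$, $Z_2(c_2)=Z_3(c_2)$ and $Z_3(0)=Z_0(0)$.
\item[(b)] $Z_1(0)^*=Z_1(0)$.
\item[(c)] Let $\Gamma$ be the path which follows $Z_1$ from $0$ to $c_1$, then $Z_2$ from $c_1$ to $c_2$, and then $Z_3$ from $c_2$ back to $0$. The increment of $\arg Q$ along $\Gamma$ is $-\pi$.
\item[(d)] The profiles $h_1,h_2,h_3$ satisfy
\begin{equation}
S:=\int_0^{c_1}h_1+\int_{c_1}^{c_2}h_2-\int_0^{c_2}h_3=-\frac{\pi}{144}.\label{eq:S}
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Write $\nu=4k_1+3k_2+12k$ with $k_1\in\{-1,0,1\}$, $k_2\in\{0,1,2,3\}$ and $k\in\{0,1,2\}$. Then $k_1$ labels the block and $(k_1,k_2)$ labels the triple. Let $(\tau_0,\tau_1,\tau_2)=(1,-1,-1)$, and put
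\[
\alpha(\theta)=2\arcsin\Big(\sqrt{\tfrac32}\,\sin\big(\tfrac\pi4-\tfrac\theta2\big)\Big),\qquad
\beta(\varphi)=2\arccos\Big(\sqrt{\tfrac12}\,\sin\big(\tfrac\pi4-\tfrac\varphi2\big)\Big).
\]
These functions are smooth in a neighbourhood of $[0,\pi/2]$, and
\begin{gather*}
1+2\cos\alpha(\theta)=3\sin\theta,\qquad1+2\cos\beta(\varphi)=-\sin\varphi,\\
\alpha(0)=\beta(0)=2\pi/3,\qquad\alpha(\pi/2)=0,\qquad\beta(\pi/2)=\pi.
\end{gather*}
Given angles $\theta,\varphi$ and two switches $\sigma,\sigma'\in\{0,1\}$, define $(u_\nu,v_\nu)$ by the following table.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|l||l|l|}
\hline
 & k_1=0 & k_1=\pm1\\
\hline
k_2=0 & (0,\lambda_k(\alpha(\theta)))\text{ if }\sigma=0 & (0,\lambda_k(\beta(\varphi)))\text{ if }\sigma'=0\\
 & (\cos\theta,\sin\theta)\text{ if }\sigma=1 & (\cos\varphi,\tau_k\sin\varphi)\text{ if }\sigma'=1\\
\hline
k_2=1,2 & (\cos\theta,\sin\theta) & (\cos\varphi,\tau_k\sin\varphi)\\
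\hline
k_2=3 & (\cos\theta,\sin\theta) & (h(\frac13\sin\varphi),-\frac13\sin\varphi)\\
\hline
\end{array}
\]
Condition (i) is clear. Condition (ii) holds because the mean of $v$ over a triple is $\sin\theta$ when $k_1=0$ and $-\frac13\sin\varphi$ otherwise. Condition (iii) is the equation
\begin{equation}
(3+\sigma)\cos\theta=(2+\sigma')\cos\varphi+h(\tfrac13\sin\varphi).\label{eq:link}
\end{equation}
When it holds, $\widetilde u(0)$ is real and $\widetilde v(0)$ equals
\[
x=\tfrac19(3\sin\theta-2\sin\varphi).
\]
By lemma \ref{lem:triple}, the entries do not depend on $\sigma$ when $\theta=\pi/2$, and they do not depend on $\sigma'$ when $\varphi=\pi/2$.

The right side of (\ref{eq:link}) has negative derivative on $(0,\pi)$. For $\sigma'=1$ it vanishes at $\varphi_*=\arccos(-1/\sqrt{10})$. We use three cases:
\[
\begin{array}{lll}
Z_1: & (\sigma,\sigma')=(0,0), & 0\le\varphi\le\pi/2,\\
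Z_2: & (\sigma,\sigma')=(0,1), & \pi/2\le\varphi\le\varphi_*,\\
Z_3: & (\sigma,\sigma')=(1,1), & 0\le\varphi\le\varphi_*.
\end{array}
\]
In each case (\ref{eq:link}) determines $\theta=\theta(\varphi)\in[0,\pi/2]$. Near any $\varphi>0$ in the stated range this function extends smoothly and has $\theta'>0$. The point $\varphi=0$ occurs only with $\sigma=\sigma'$, and near it (\ref{eq:link}) reads
\[
4(3+\sigma)\sin^2(\theta/2)=(2+\sigma+\tfrac19)\varphi^2(1+O(\varphi^2)),
\]
the last factor being analytic. Hence $\theta$ extends smoothly across $0$ too, and
\[
\theta'(0)=\Big(\frac{2+\sigma+1/9}{3+\sigma}\Big)^{1/2}>\frac23.
\]

We claim that
\[
9\,\frac{dx}{d\varphi}=3\theta'\cos\theta-2\cos\varphi>0
\]
on each of the three closed ranges. At $\varphi=0$ we have just seen this. If $\pi/2\le\varphi\le\varphi_*$ then $\cos\theta\ge0\ge\cos\varphi$, and by (\ref{eq:link}) the two cosines do not both vanish. It remains to consider $0<\varphi<\pi/2$, where $\sigma=\sigma'$. Here $h(\frac13\sin\varphi)>\cos\varphi$, so $0<\theta<\varphi$. Differentiating (\ref{eq:link}) gives $(3+\sigma)\theta'\sin\theta\ge(2+\sigma)\sin\varphi$, so $\theta'>\frac23$, and the claim follows.

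We may therefore use $x$ as the parameter on a neighbourhood of each range, and this defines the three branches. Let $c_1$ and $c_2$ be the values of $x$ at the ends of the range of $Z_2$. Then $0<c_1<c_2=\frac19(3-6/\sqrt{10})<\frac14$. Property (a) holds since $\varphi=\pi/2$ at $c_1$, $\theta=\pi/2$ at $c_2$, and $\theta=\varphi=0$ at $0$.

In $Z_1(0)$ the entry at $\nu=4k_1+12k$ is $(0,ie^{2\pi ik/3})$ and all other entries are $(1,0)$. Negating such a $\nu$ negates $k_1$ and negates $k$ modulo $3$. This gives (b).

For (c) and (d), follow each entry along $\Gamma$. An entry with $k_2\ne0$ has the form $(\cos\psi,\sin\psi)$ throughout, where $\psi$ is continuous and vanishes at both ends of $\Gamma$. An entry with $k_2=0$ first has $u_\nu=0$, and after its switch it has the form $(\cos\psi,\sin\psi)$. If $k_1=0$ then $\psi=\theta$ goes from $\pi/2$ to $0$. If $k_1=\pm1$ then $\psi=\tau_k\varphi$ goes from $\tau_k\pi/2$ to $0$. The sum of all the increments of $\psi$ is thus
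\[
-\tfrac\pi2\big(3+2(\tau_0+\tau_1+\tau_2)\big)=-\tfrac\pi2.
\]
The increment of $\arg Q$ is twice this, which is (c).

Finally, lemma \ref{lem:dft} and Parseval's identity give $\frac1{36}\sum u_\nu\,dv_\nu=h_j(x)\,dx$ on $Z_j$. For each entry $u_\nu\,dv_\nu$ is either $0$ or $\cos^2\psi\,d\psi$. The integral of $\cos^2\psi$ between two multiples of $\pi/2$ is half their difference. So $S=\frac1{36}\cdot\frac12\cdot(-\frac\pi2)$.
\end{proof}

\subsection{Intermediate remarks}

These remarks are not used in the proof. It would be simpler to let $(u,v)$ travel around the circle $u^2+v^2=1$. But then $u=\pm h(v)$ has square root singularities, and a lacunary $v\in C^{1/3}$ does not give $u\in C^{1/3}$. The purpose of lemma \ref{lem:branches} is to replace these turning points by crossings of branches, each of which is a smooth graph over $x$. The entries $(0,\lambda_k)$ allow $\Gamma$ to start at a self-reflected configuration with $Q=-1$. This is why $\Gamma$ and its reflection together change the difference of the winding numbers by an odd amount.

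The area $S$ is an obstruction to a smooth solution, since $\int Y\,dX=0$ for smooth real functions with disjoint spectra. We shall dilute the obstruction by traversing $\Gamma$ and its reflection only once in $K$ periods of $X$. It is then small enough to be carried off to infinite frequency by a small lacunary series.

\subsection{The lacunary construction}\label{sec:lac}

Fix $b_*\in I_3$ with $c_2<b_*<\frac14$. Fix compact intervals $I_j'\subset I_j$ whose interiors contain $[0,c_1]$, $[c_1,c_2]$ and $[0,b_*]$ respectively, and extend $h_j$ from $I_j'$ to a smooth real function on $\mathbb{R}$. Define $0<s_1^*<s_2^*<\pi/2$ by $b_*\sin s_j^*=c_j$.

Let $m\equiv2\pmod4$ be large. All constants below are independent of $m$ and of the other parameters, and $o(1)$ is uniform in those parameters as $m\to\infty$.

Put $J_n(b)=2\langle h(b\sin t)\cos nt\rangle$. We have $h(x)=1-\sum_{k\ge1}\gamma_kx^{2k}$ with $ck^{-3/2}\le\gamma_k\le1$. Since $m/2$ is odd, expanding the powers of the sine gives
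\begin{equation}
J_m(b)=2\sum_{k\ge m/2}\gamma_k\binom{2k}{k-m/2}\Big(\frac b2\Big)^{2k}.\label{eq:Jm}
\end{equation}
Define
\begin{gather*}
J=J_m(b_*),\qquad\kappa_*=-\tfrac12\langle h''(b_*\sin t)\rangle>0,\qquad\epsilon=\sqrt{2J/\kappa_*},\\
a_q=\epsilon2^{-q/3}\quad(q\ge0),\qquad N_q=2^{q-1}m\quad(q\ge1),\qquad K=\Big\lceil\frac{2|S|}{\pi ma_1J}\Big\rceil.
\end{gather*}
Note that $\epsilon$ is exponentially small in $m$, that $K\to\infty$, and that
\begin{equation}
\kappa_*a_1a_2=J,\qquad a_qa_{q+1}=\tfrac12a_{q-1}^2,\qquad1/K\le Cm\epsilon^3.\label{eq:relations}
\end{equation}

Our unknowns are real numbers $\zeta,\xi_1,\xi_2,\dotsc,s_1,s_2$. They range over the set
\[
\mathcal{P}=\big\{|\zeta|\le1,\quad|\xi_q|\le1\text{ for all }q,\quad|s_j-s_j^*|\le m^{-1/2}\text{ for }j=1,2\big\},
\]
which is convex, and compact in the product topology. By (\ref{eq:Jm}), $J_m(b)/b^m$ is positive and increasing. Hence the equation $J_m(b)=e^\zeta J$ defines $b$ as a continuous function of $\zeta$, with $|\log(b/b_*)|\le1/m$. Set
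\begin{equation}
X(t)=b\sin t-\sum_{q\ge1}x_q\sin N_qt,\qquad x_q=a_qe^{\xi_q}.\label{eq:X}
\end{equation}
Then $\Vert X-b_*\sin t\Vert_\infty\le C/m$. Also $X\in C^{1/3}$, because $\sum_qN_q^{-1/3}\min\{N_q\delta,2\}\le C\delta^{1/3}$.

Put $s_0=0$ and $s_3=\pi$. For $0\le t\le\pi K$ and $|x|\le\frac12$ define
\[
H(t,x)=\begin{cases}
h_j(x) & s_{j-1}\le t<s_j,\quad j=1,2,3,\\
h(x) & \pi\le t\le\pi K.
\end{cases}
\]
For $-\pi K<t<0$ put $H(t,x)=H(-t,-x)$, and extend $2\pi K$-periodically in $t$. Let
\[
Y(t)=H(t,X(t)),\qquad\kappa=-\tfrac12\langle\partial_x^2H(t,X(t))\rangle=\kappa_*+o(1).
\]
The function $Y$ is real and even. So its spectrum is disjoint from that of $X$ as soon as all the numbers
\[
E_0=2\langle Y\cos t\rangle,\qquad E_q=2\langle Y\cos N_qt\rangle\quad(q\ge1)
\]
vanish. These numbers, as well as $\kappa$ and $X(s_j)$, are continuous functions on $\mathcal{P}$.

We need one estimate for the functions $B_k(t)=h^{(k)}(b\sin t)$, $k=0,1,2$. Their Taylor series give $|\widehat{B_k}(n)|\le Cn^2b^{|n|}\le Cb^{15|n|/16}$ for $n\ne0$. On the other hand (\ref{eq:Jm}) gives $\epsilon^2\ge cm^{-3/2}(b_*/2)^m$, and $b_*/2>b_*^{3/2}$ because $b_*<\frac14$. So $b^m\le\epsilon^{4/3}$ for large $m$, and therefore
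\begin{equation}
|\widehat{B_k}(n)|\le C\epsilon^{5|n|/(4m)}\qquad(n\neq0).\label{eq:B}
\end{equation}
Since $\epsilon^{2^p}\le\epsilon2^{-p}$ for $p\ge0$, it follows that
\begin{equation}
|\widehat{B_2}(n)|\le Ca_p\quad(|n|\ge N_{p+1}),\qquad|J_{N_q}(b)|\le Ca_q^{5/2}\quad(q\ge2).\label{eq:B2}
\end{equation}

\begin{lem}\label{lem:low}
Let $p\ge0$, let $L(t)=b\sin t-\sum_{1\le j\le p}x_j\sin N_jt$, and let $G_k(t)=\partial_x^kH(t,L(t))$ for $k=0,1,2$. Then for every integer $n$ with $|n|\ge N_{p+1}$,
\begin{equation}
|\widehat{G_k}(n)-\widehat{B_k}(n)|\le Ca_p^3+Ca_p(N_p/|n|)^4,\label{eq:low}
\end{equation}
where the second term is absent if $p=0$. In particular $|\widehat{G_2}(n)|\le Ca_p$.
\end{lem}

\begin{proof}
Write $G_k-B_k=D+P$, where $D=h^{(k)}(L)-B_k$. The function $D$ is smooth and $2\pi$-periodic. The function $P$ vanishes for $\pi<|t|\le\pi K$ and is smooth on each of the six intervals into which $0,\pm s_1,\pm s_2$ cut $[-\pi,\pi]$.

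Suppose $p\ge1$. For $1\le r\le4$ the $r$-th derivative of $L-b\sin t$ is at most $Ca_pN_p^r$, since the terms grow geometrically. The function itself is at most $C\epsilon\le Ca_pN_p$. The chain rule now gives
\[
|D^{(4)}|\le Ca_pN_p^4,\qquad|P^{(r)}|\le C(1+a_pN_p^r)\quad(0\le r\le4),
\]
the second bound holding on each of the six intervals. Integrate by parts four times. For $D$ we get $|\widehat D(n)|\le Ca_p(N_p/|n|)^4$. For $P$ there are boundary terms, and the mean is over a period of length $2\pi K$, so
\[
|\widehat P(n)|\le\frac CK\Big(\sum_{r=0}^3\frac{1+a_pN_p^r}{|n|^{r+1}}+\frac{1+a_pN_p^4}{|n|^4}\Big)\le\frac C{K|n|}+Ca_p\Big(\frac{N_p}{|n|}\Big)^4.
\]
If $p=0$ then $D=0$, and one integration by parts gives $|\widehat P(n)|\le C/(K|n|)$.

In both cases $|n|\ge2^pm$, so (\ref{eq:relations}) gives $1/(K|n|)\le C\epsilon^32^{-p}=Ca_p^3$. This proves (\ref{eq:low}). The last assertion follows from (\ref{eq:B2}).
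\end{proof}

\begin{lem}\label{lem:equations}
Uniformly on $\mathcal{P}$ and in $q$,
\begin{align}
E_0&=\frac{ma_1J}{b_*}\big(e^{\zeta+\xi_1}-1+o(1)\big),\label{eq:E0}\\
E_1&=J_m(b)-\kappa x_1x_2+O(a_1^{5/2}),\label{eq:E1}\\
E_q&=\kappa\big(\tfrac12x_{q-1}^2-x_qx_{q+1}\big)+O(a_q^{5/2})\qquad(q\ge2).\label{eq:Eq}
\end{align}
\end{lem}

\begin{proof}
Fix $q\ge1$. Put $\ell=\lceil\frac12\log_2(1/a_q)\rceil$, which is at least $2$, and $p=\max\{q-\ell,0\}$. Then $a_p\le2^{\ell/3}a_q\le Ca_q^{5/6}$, and if $p\ge1$ then $N_p/N_q=2^{-\ell}\le a_q^{1/2}$. With the notations of lemma \ref{lem:low} we therefore have $a_p^3\le Ca_q^{5/2}$ and
\begin{equation}
|\widehat{G_k}(n)-\widehat{B_k}(n)|\le Ca_q^{5/2}\qquad\text{for }|n|\ge\max\{N_{p+1},N_q/2\}.\label{eq:high}
\end{equation}
Let $R=X-L=-\sum_{j>p}x_j\sin N_jt$. The absolute values of its Fourier coefficients have sum at most $Ca_p$. The sum defining $R$ includes the indices $q$ and $q+1$, and also $q-1$ if $q\ge2$. By Taylor's formula,
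\[
Y=G_0+G_1R+\tfrac12G_2R^2+O(a_p^3).
\]
We compute the contribution of the first three terms to $E_q$.

By (\ref{eq:high}), $G_0$ contributes $J_{N_q}(b)+O(a_q^{5/2})$. When $q\ge2$ this is $O(a_q^{5/2})$ by (\ref{eq:B2}).

Next,
\[
2R\cos N_qt=-\sum_{j>p}x_j\big(\sin(N_j+N_q)t+\sin(N_j-N_q)t\big).
\]
This has no constant term. Each of its frequencies $n$ is even and satisfies the condition in (\ref{eq:high}). Since $B_1(t+\pi)=-B_1(t)$, we have $\widehat{B_1}(n)=0$ for even $n$. Hence $G_1R$ contributes $O(a_q^{5/2})$.

All frequencies of $R^2\cos N_qt$ are multiples of $N_{p+1}$, and the absolute values of its coefficients have sum at most $Ca_p^2$. By the last assertion of lemma \ref{lem:low},
\[
\langle G_2R^2\cos N_qt\rangle=\langle G_2\rangle\langle R^2\cos N_qt\rangle+O(a_p^3).
\]
Here $\langle G_2\rangle=-2\kappa+O(a_p)$. The only ways to write $N_q$ as a sum or difference of two of the $N_j$ are $N_{q-1}+N_{q-1}$ and $N_{q+1}-N_q$. Thus
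\[
2\langle R^2\cos N_qt\rangle=x_qx_{q+1}-\tfrac12x_{q-1}^2,
\]
with the last term omitted when $q=1$. This proves (\ref{eq:E1}) and (\ref{eq:Eq}).

For (\ref{eq:E0}) let $W=X-b\sin t$, so that
\[
h(X)=B_0+B_1W+\tfrac12B_2W^2+O(\epsilon^3).
\]
The functions $B_0$ and $B_2W^2$ are $\pi$-periodic, hence orthogonal to $\cos t$. Since $bB_1\cos t=B_0'$, integration by parts and (\ref{eq:B2}) give
\[
2\langle B_1W\cos t\rangle=\frac1b\sum_{q\ge1}N_qx_qJ_{N_q}(b)=\frac mbx_1J_m(b)+O(m\epsilon^{7/2}).
\]
The difference $Y-h(X)$ is even and vanishes for $\pi<|t|\le\pi K$. As $m\to\infty$ we have $s_j\to s_j^*$, and $X\to b_*\sin t$ uniformly. Substituting $x=b_*\sin t$ in the limiting integral, the terms with $h$ cancel and we obtain
\[
2\langle(Y-h(X))\cos t\rangle=\frac2{\pi K}\int_0^\pi(Y-h(X))\cos t\,dt=\frac2{\pi K}\Big(\frac S{b_*}+o(1)\Big).
\]
Since $S<0$, the choice of $K$ makes this $-(ma_1J/b_*)(1+o(1))$. Finally, $x_1J_m(b)=a_1Je^{\zeta+\xi_1}$, and the errors $O(\epsilon^3)$ and $O(m\epsilon^{7/2})$ are $o(ma_1J)$. This gives (\ref{eq:E0}).
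\end{proof}

\begin{lem}\label{lem:fixed}
For $m$ sufficiently large there is a point of $\mathcal{P}$ at which $X(s_1)=c_1$, $X(s_2)=c_2$, and the spectra of $X$ and $Y$ are disjoint.
\end{lem}

\begin{proof}
Define functions $\eta_0,\eta_1,\dotsc$ on $\mathcal{P}$ by
\begin{align*}
E_0&=\frac{ma_1J}{b_*}\big(e^{\zeta+\xi_1}-e^{\eta_0}\big),\\
E_1&=J\big(e^{\zeta+\eta_1}-e^{\xi_1+\xi_2}\big),\\
E_q&=\kappa a_qa_{q+1}\big(e^{2\xi_{q-1}+\eta_q}-e^{\xi_q+\xi_{q+1}}\big)\qquad(q\ge2).
\end{align*}
By lemma \ref{lem:equations} and (\ref{eq:relations}) they are well defined, real and continuous, with $\eta_0,\eta_1=o(1)$ and $|\eta_q|\le Ca_q^{1/2}$ for $q\ge2$. So $\sum|\eta_q|$ converges uniformly and is $o(1)$. The equations $E_q=0$, $q\ge0$, are equivalent to
\begin{equation}
\begin{gathered}
\zeta+\xi_1=\eta_0,\qquad\xi_1+\xi_2-\zeta=\eta_1,\\
\xi_q+\xi_{q+1}-2\xi_{q-1}=\eta_q\quad(q\ge2).
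\end{gathered}\label{eq:system}
\end{equation}

Given a point of $\mathcal{P}$, evaluate the $\eta_q$ there and put, for $q\ge1$,
\[
\Delta_q=\sum_{r\ge0}(-1)^r2^{-r-1}\eta_{q+1+r}.
\]
Then $\Delta_q+2\Delta_{q-1}=\eta_q$ for $q\ge2$, and $\sum|\Delta_q|\le\sum|\eta_q|$. Define a new point by
\begin{gather*}
\xi_1'=\tfrac13(\eta_0+\eta_1-\Delta_1),\qquad\xi_{q+1}'=\xi_q'+\Delta_q,\qquad\zeta'=\eta_0-\xi_1',\\
s_j'=s_j-\frac{X(s_j)-c_j}{b_*\cos s_j^*}\qquad(j=1,2).
\end{gather*}
The numbers $\zeta'$ and $\xi_q'$ solve the linear system (\ref{eq:system}) with the given right hand sides, and they are $o(1)$ uniformly in $q$. Since $|s_j-s_j^*|^2\le1/m$, we also have
\[
X(s_j)-c_j=(s_j-s_j^*)b_*\cos s_j^*+O(1/m),
\]
so $s_j'=s_j^*+O(1/m)$.

For large $m$ we have thus defined a continuous map of $\mathcal{P}$ into itself. By the Schauder--Tychonoff theorem, a continuous map of a nonempty compact convex subset of a locally convex space into itself has a fixed point. At a fixed point (\ref{eq:system}) holds and $X(s_j)=c_j$, as required.
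\end{proof}

\begin{proof}[Proof of the theorem]
Take the point given by lemma \ref{lem:fixed}, with $m$ so large that $X([s_{j-1},s_j])\subset I_j'$ for $j=1,2,3$. Define a path of configurations $z(t)=(u_\nu(t),v_\nu(t))_\nu$ by
\[
z(t)=\begin{cases}
Z_j(X(t)) & s_{j-1}\le t\le s_j,\quad j=1,2,3,\\
Z_0(X(t)) & \pi\le t\le\pi K,\\
z(-t)^* & -\pi K\le t\le0.
\end{cases}
\]
We have $X(s_1)=c_1$, $X(s_2)=c_2$, and $X=0$ at all multiples of $\pi$. By (a) and (b) of lemma \ref{lem:branches}, the definitions therefore agree where they overlap. On each of finitely many closed intervals $z$ is a smooth function of $X$, so $z\in C^{1/3}$. All entries of $z(\pm\pi K)$ are $(1,0)$. Finally, the mean of the $u_\nu(t)$ is $Y(t)$ and the mean of the $v_\nu(t)$ is $X(t)$. For negative $t$ this uses that $Y$ is even and $X$ is odd.

Now lay the $36$ paths end to end. That is, define $u$ and $v$ on $\mathbb{R}/2\pi\mathbb{Z}$ by
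\[
(u,v)\Big(\frac{2\pi\nu+t/K}{36}\Big)=(u_\nu(t),v_\nu(t)),\qquad|t|\le\pi K,
\]
and let $f=u+iv$ and $g=u-iv$. Both are maps into $\mathbb{T}$ of class $C^{1/3}$. The relation $z(-t)=z(t)^*$ gives $f(-y)=\overline{f(y)}$ and $g(-y)=\overline{g(y)}$ for all $y$, so their Fourier coefficients are real.

For $l\in\mathbb{Z}$,
\[
\widehat u(l)=\frac1{2\pi K}\int_{-\pi K}^{\pi K}\widetilde{u(t)}(l)\,e^{-ilt/(36K)}\,dt,
\]
where $\widetilde{u(t)}$ is the transform of the sequence $(u_\nu(t))_\nu$, and similarly for $v$. If $36\nmid l$ then $\widehat u(l)\widehat v(l)=0$ by lemma \ref{lem:dft}. If $l=36Kn$ with $n\in\frac1K\mathbb{Z}$, then $\widehat u(l)\widehat v(l)=\widehat Y(n)\widehat X(n)=0$ by lemma \ref{lem:fixed}. Hence $\widehat f(l)=\pm\widehat g(l)$ for all $l$.

The number $2\pi\wind(f/g)$ is the increment of $\arg Q(z(t))$ over $[-\pi K,\pi K]$. Each branch is defined on an interval, so the increment along it depends only on the initial and final values of $X$. The increment is therefore $-\pi$ over $[0,\pi]$, by (c) of lemma \ref{lem:branches}, and $0$ over $[\pi,\pi K]$. Since $Q(z^*)=\overline{Q(z)}$, it is again $-\pi$ over $[-\pi K,0]$. Thus $\wind g-\wind f=1$.

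To prescribe the winding numbers, put $d=d_2-d_1$ and $r=d_1-d\wind f$. The maps $e^{iry}f(dy)$ and $e^{iry}g(dy)$ have winding numbers $d_1$ and $d_2$, and they keep all the other properties.
\end{proof}

\begin{proof}[Proof of the corollary]
If $\liminf\omega(\delta)\delta^{-1/3}>0$ then $C^{1/3}\subset C^\omega$. If $p>3$ then $C^{1/3}\subset W^{1/p,p}$, because $|x-y|^{p/3-2}$ is integrable. In both cases the theorem applies.

For the converse we recall Kahane's computation \cite{K05}. Write $f=e^{i\phi}$ with $\phi$ continuous on $\mathbb{R}$. For small $\delta>0$,
\[
\sum|\widehat f(n)|^2\sin n\delta=\big\langle\sin(\phi(t+\delta)-\phi(t))\big\rangle=\delta\wind f+O\big(\omega(\delta;f)^3\big).
\]
So two maps in $C^\omega$ whose coefficients have the same moduli satisfy $|\wind f-\wind g|\le C\omega(\delta)^3/\delta$ for all small $\delta$. If the lower limit is zero, their winding numbers agree. Finally, Brezis \cite[theorem 5]{B06} proved that $\delta^{-1}\sum|\widehat f(n)|^2\sin n\delta\to\wind f$ for all $\mathbb{T}$-valued $f\in W^{1/3,3}$, and this class contains the $\mathbb{T}$-valued maps in $W^{1/p,p}$ for $1<p\le3$.
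\end{proof}

\end{document}
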